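\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ER}{Erd\H{o}s--R\'enyi }

\begin{document}

\title{A binomial identity and the central limit theorem\\ for the \ER giant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the central limit theorem for the size
of the giant component of the supercritical \ER graph. It rests on one
polynomial identity for the number of vertices connected to a fixed set. Real
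values of the variable locate the giant, and imaginary values give the
characteristic function of its fluctuations. The same identity also shortens
R\'ath's derivation \cite{rath} of the subcritical susceptibility expansion.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\cG_{n,p}$ be the \ER graph \cite{er} on $[n]=\{1,\dots,n\}$, whose
$\binom n2$ possible edges are present independently with probability $p<1$.
We write $\P$ and $\E$ for its law and expectation, and we put $q=1-p$.

For $m\in[n]$, let $\cC_m$ be the union of the vertex sets of the components
that meet $[m]$, and let $T_m=|\cC_m|$. Thus $T_1$ is the size of the component
of vertex $1$. Let $L_1\ge L_2$ be the sizes of the two largest components,
with $L_2=0$ if the graph is connected.

Everything in this note is derived from the following identity.

\begin{prop}\label{prop:id}
For all $m\in[n]$ and $z\in\mathbb{C}$,
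\begin{equation}\label{eq:id}
\E\Big[\big(1+z\,q^{-T_m}\big)^{n-T_m}\Big]=(1+z)^{n-m}.
\end{equation}
\end{prop}

The proof takes one paragraph and is given in Section~\ref{sec:id}.

\begin{remark}\label{rem:origin}
The coefficient of $z^j$ in \eqref{eq:id} is the relation
\begin{equation}\label{eq:coef}
\E\left[\binom{n-T_m}{j}q^{-jT_m}\right]=\binom{n-m}{j},
\end{equation}
which is known. For $m=1$ it is R\'ath's formula \cite[Proposition~1.1]{rath}
with parameter $-j$; see Remark~\ref{rem:rath}. For general $m$ it is a
final-size identity for the Reed--Frost epidemic with $m$ initial infectives;
see Ball \cite{ball86,ball19} and Picard and Lef\`evre \cite{pl}. Our
contribution is the use made of the summed form \eqref{eq:id}, in which $z$ may
be complex.
\end{remark}

From now on we use the parametrization of \cite{rath}:
\begin{equation}\label{eq:p}
p=1-e^{-t/n},\qquad\text{so that}\qquad q^{-T_m}=e^{tT_m/n}.
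\end{equation}
The first application is to the subcritical graph. The statement is
\cite[Theorem~1.4]{rath}, which recovers results of \cite{fhhh} and \cite{jl}.

\begin{theorem}\label{thm:sub}
For $0\le t\le 1-n^{-1/3}$ we have, with absolute implied constants,
\begin{align}
\E[T_1]&=\frac1{1-t}+\frac{t^2/2-t}{(1-t)^4\,n}
 +\cO\left(\frac1{(1-t)^7\,n^2}\right),\label{eq:first}\\
\E[T_1^2]&=\frac1{(1-t)^3}+\cO\left(\frac1{(1-t)^6\,n}\right).\label{eq:second}
\end{align}
\end{theorem}

We prove Theorem~\ref{thm:sub} in Section~\ref{sec:sub}.

Our main purpose is to prove the central limit theorem for the giant,
\cite[Theorem~1.6]{rath}. For $t>1$, the function
\begin{equation}\label{eq:phi}
\varphi(x)=-tx-\ln(1-x),\qquad 0\le x<1,
\end{equation}
is strictly convex, vanishes at $0$ with negative slope, and tends to $+\infty$
at $1$. Hence it has exactly one zero $\theta\in(0,1)$. It is negative on
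$(0,\theta)$ and positive on $(\theta,1)$, and
\begin{equation}\label{eq:theta}
(1-\theta)e^{t\theta}=1,\qquad \varphi'(\theta)=\frac1{1-\theta}-t>0.
\end{equation}

\begin{theorem}\label{thm:clt}
Fix $t>1$. As $n\to\infty$,
\begin{equation}\label{eq:clt}
\frac{L_1-\theta n}{\sqrt n}\ \Longrightarrow\ \mathcal N(0,\sigma^2),
\qquad\text{where}\qquad
\sigma=\frac{\sqrt\theta}{\varphi'(\theta)\sqrt{1-\theta}},
\end{equation}
and $\Longrightarrow$ denotes convergence in distribution.
\end{theorem}

We prove Theorem~\ref{thm:clt} in Section~\ref{sec:clt}, which depends only on
Section~\ref{sec:id}. The probabilistic tools are Markov's inequality, bounded
convergence, Slutsky's lemma and L\'evy's continuity theorem. The existence,
uniqueness and approximate size of the giant are obtained along the way. There
is no exploration process, and no other central limit theorem is invoked.

\begin{remark}\label{rem:earlier}
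Theorem~\ref{thm:clt} goes back to Stepanov \cite{stepanov}; see also
\cite{bbv,ml,pittel}.
\begin{enumerate}[(i)]
\item The closest proof is that of R\'ath \cite{rath}. From it we take the idea
of reading an exact identity as a generating function and expanding it on the
scale $n^{-1/2}$. R\'ath's parameter is real, so his integrand is exponentially
large on unlikely events, and five ranges of component sizes have to be
estimated separately. In \eqref{eq:id} we can take $z=\ii\alpha/\sqrt n$. After
division by $(1+z)^n$ the integrand is then \emph{bounded}, so a law of large
numbers is all that is needed to pass to the limit. That law follows from
\eqref{eq:id} with $z$ a small real constant.

\item The other short proofs that we know rely on a more advanced limit
theorem. Bollob\'as and Riordan \cite{br} control the path of an exploration
process and apply a martingale central limit theorem. Corujo, Lemaire and Limic
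\cite{cll} use the encoding of the graph by simultaneous breadth-first walks,
Donsker's theorem for empirical processes, and Skorokhod's representation.
Anastos, Erde, Kang and Pfenninger \cite{aekp} combine the Efron--Stein
inequality with a central limit theorem for neighbourhood counts, proved by
Stein's method. These methods also reach results not considered here: the
barely supercritical regime \cite{br,cll}, process limits \cite{cll}, and the
$k$-core \cite{aekp}.

\item Replacing the giant by the cluster of a slowly growing set of seeds is a
standard device. It corresponds to an epidemic with many initial infectives
\cite{vbml,ml}, and it is used together with a martingale central limit theorem
by Ma and Sun \cite[Section~3.1]{masun}.
\end{enumerate}
\end{remark}

\section{Proof of Proposition \ref{prop:id}}\label{sec:id}

\begin{proof}[Proof of Proposition \ref{prop:id}]
Fix $J\subseteq[n]\setminus[m]$. Let $\cC'$ be the set of vertices connected to
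$[m]$ in the graph $\cG_{n,p}-J$ obtained by deleting $J$. Then $\cC_m$ avoids
$J$ if and only if there is no edge between $J$ and $\cC'$, and in that case
$\cC_m=\cC'$. Given $\cG_{n,p}-J$, this event has probability $q^{|J||\cC'|}$.
Therefore
\begin{equation}\label{eq:J}
\E\big[q^{-|J|T_m}\,\mathbf 1\{J\cap\cC_m=\emptyset\}\big]=1.
\end{equation}
Multiply by $z^{|J|}$ and sum over $J$. The binomial theorem, applied on each
side, gives \eqref{eq:id}.
\end{proof}

We will use \eqref{eq:id} in exponential form. For $t\ge0$, $x\in[0,1]$ and
$|z|\le e^{-t}/2$, define
\begin{equation}\label{eq:defs}
\psi(z,x)=(1-x)\ln(1+ze^{tx})-\ln(1+z),\qquad
a_r(x)=(1-x)e^{rtx}-1,
\end{equation}
where $\ln$ is the principal branch and $r=1,2,\dots$.

\begin{lemma}\label{lem:exp}
Let $K=2(1+t)e^{3t}$. For $m\in[n]$, $x\in[0,1]$ and $|z|\le e^{-t}/2$,
\begin{gather}
\E\big[e^{n\psi(z,T_m/n)}\big]=(1+z)^{-m},\label{eq:exp}\\
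|\psi(z,x)-za_1(x)|\le K|z|^2x,\label{eq:ord1}\\
\big|\psi(z,x)-za_1(x)+\tfrac12z^2a_2(x)\big|\le K|z|^3x.\label{eq:ord2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:p}, dividing \eqref{eq:id} by $(1+z)^n$ gives \eqref{eq:exp}.
Expanding the logarithms, we have
$\psi(z,x)=\sum_{r\ge1}(-1)^{r-1}a_r(x)z^r/r$. Since $a_r(0)=0$ and
$|a_r'|\le(1+rt)e^{rt}$ on $[0,1]$, the $r$th term has modulus at most
$(1+t)(|z|e^t)^r x$. Summing this geometric series from $r=2$ and from $r=3$
gives \eqref{eq:ord1} and \eqref{eq:ord2}.
\end{proof}

\begin{remark}\label{rem:rath}
Although we do not need it, let us note how R\'ath's full formula follows. Put
$g(j,k)=q^{jk}\prod_{i=0}^{k-1}\frac{n+j-i}{n-i}$, and let $\P_N$ be the law of
$\cG_{N,p}$. The formula states that
\[
\E[g(j,T_1)]=\frac{n+j}{n}\,\P_{n+j}[T_1\le n]\qquad\text{for integers }j>-n.
\]
For $0\le j<n$ we have $g(-j,k)=q^{-jk}\binom{n-k}{j}/\binom nj$, so
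\eqref{eq:coef} covers the nonpositive parameters. For $j>0$ and $k\in[n]$, the
deletion argument above with $J=[n+j]\setminus[n]$, and then symmetry, give
\[
q^{jk}\,\P_n[T_1=k]=\P_{n+j}\big[T_1=k,\ \cC_1\subseteq[n]\big]
=\P_{n+j}[T_1=k]\prod_{i=1}^{k-1}\frac{n-i}{n+j-i}.
\]
This is the change of measure of \cite[Lemma~2.1]{rath}. Dividing by the
product and summing over $k$ gives the formula.
\end{remark}

\section{Proof of Theorem \ref{thm:sub}}\label{sec:sub}

As in \cite[Section~3]{rath}, we first bound the moments and then solve two
equations for the first two of them. Write $T=T_1$ and $\eps=1-t$, so that
$\eps\le1$, $\eps^3n\ge1$ and $K\le4e^3$.

\begin{proof}[Proof of Theorem \ref{thm:sub}]
We have $a_1(x)\le e^{-\eps x}-1\le-\eps x/2$ on $[0,1]$. With
$\gamma=1/(16e^3)$, \eqref{eq:ord1} therefore gives
$\psi(-\gamma\eps,x)\ge\gamma\eps^2x/4$. By \eqref{eq:exp},
\[
\E\big[e^{\gamma\eps^2T/4}\big]\le(1-\gamma\eps)^{-1}\le1+2\gamma\eps.
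\]
Since $e^y\ge1+y^r/r!$ for $y\ge0$, it follows that
\begin{equation}\label{eq:mom}
\E[T^r]=\cO(\eps^{1-2r}),\qquad r=1,2,3,4.
\end{equation}

Let $A_r=na_r(T/n)$. The coefficients of $z$ and $z^2$ in \eqref{eq:exp}, with
$m=1$, give
\begin{equation}\label{eq:two}
\E[A_1]=-1,\qquad \E[A_1^2]=2+\E[A_2].
\end{equation}
By Taylor's theorem,
\begin{gather*}
A_1=-\eps T+\Big(\frac{t^2}2-t\Big)\frac{T^2}n+\cO\Big(\frac{T^3}{n^2}\Big),
\qquad
A_1^2=\eps^2T^2+\cO\Big(\frac{\eps T^3}n+\frac{T^4}{n^2}\Big),\\
A_2=(2t-1)T+\cO\Big(\frac{T^2}n\Big).
\end{gather*}
Using \eqref{eq:mom} and $\eps^3n\ge1$, we can write \eqref{eq:two} as
\begin{align}
\eps\,\E[T]&=1+\Big(\frac{t^2}2-t\Big)\frac{\E[T^2]}n+\cO(\eps^{-5}n^{-2}),
\label{eq:A}\\
\eps^2\,\E[T^2]&=2+(2t-1)\E[T]+\cO(\eps^{-4}n^{-1}).\label{eq:B}
\end{align}
By \eqref{eq:A} and \eqref{eq:mom}, $\E[T]=\eps^{-1}+\cO(\eps^{-4}n^{-1})$.
As $2+(2t-1)/\eps=1/\eps$, inserting this in \eqref{eq:B} proves
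\eqref{eq:second}. Inserting \eqref{eq:second} in \eqref{eq:A} proves
\eqref{eq:first}.
\end{proof}

\section{Proof of Theorem \ref{thm:clt}}\label{sec:clt}

Fix $t>1$ and let $m_n=\lceil n^{1/5}\rceil$. We show that $T_{m_n}$ is
asymptotically normal and that it is close to $L_1$.

\begin{lemma}\label{lem:normal}
We have $(T_{m_n}-\theta n)/\sqrt n\Longrightarrow\mathcal N(0,\sigma^2)$.
\end{lemma}

\begin{lemma}\label{lem:close}
With probability tending to one, $L_1\le T_{m_n}\le L_1+m_n^2$.
\end{lemma}

Since $m_n^2=o(\sqrt n)$, these two lemmas imply Theorem~\ref{thm:clt}. Both
use the following tail bounds, which come from real values of $z$.

\begin{lemma}\label{lem:tails}
For every $\eta>0$ there are $\delta,c>0$ such that, for all $n$, all $m\in[n]$
and all $k\ge0$,
\begin{align}
\P[\,k\le T_m\le(\theta-\eta)n\,]&\le(1+\delta)^{-m}e^{-ck},\label{eq:low}\\
\P[\,T_m\ge(\theta+\eta)n\,]&\le2^me^{-c\theta n}.\label{eq:high}
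\end{align}
\end{lemma}

\begin{proof}
We have $a_1=e^{-\varphi}-1$ on $[0,1)$, $a_1(1)=-1$ and $a_1'(0)=t-1>0$. So
$a_1(x)/x$ extends to a continuous function on $[0,1]$ that is positive on
$[0,\theta)$ and negative on $(\theta,1]$. By compactness there is $b>0$ such
that $a_1(x)\ge bx$ on $[0,\theta-\eta]$ and $a_1(x)\le-bx$ on
$[\theta+\eta,1]$. Put $\delta=\min\{e^{-t}/2,\,b/(2K)\}$ and $c=b\delta/2$.
By \eqref{eq:ord1},
\[
\psi(\delta,x)\ge cx\quad\text{on }[0,\theta-\eta],\qquad
\psi(-\delta,x)\ge cx\quad\text{on }[\theta+\eta,1].
\]
For real $z$ the integrand in \eqref{eq:exp} is positive. Markov's inequality
with $z=\delta$ gives \eqref{eq:low}. With $z=-\delta$ it gives
\eqref{eq:high}, because $\delta\le1/2$.
\end{proof}

Take $m=m_n$ and $k=0$ in Lemma~\ref{lem:tails}. Since $m_n\to\infty$ and
$m_n=o(n)$, both bounds tend to zero, so
\begin{equation}\label{eq:lln}
X_n:=T_{m_n}/n\longrightarrow\theta\qquad\text{in probability.}
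\end{equation}

\subsection{Proof of Lemma \ref{lem:normal}}

Fix $\alpha\in\mathbb R$ and put $z=\ii\alpha/\sqrt n$, with $n$ so large that
$|z|\le e^{-t}/2$. By \eqref{eq:ord2},
\[
n\psi(z,X_n)=\ii\alpha\sqrt n\,a_1(X_n)+R_n,\qquad\text{where}\qquad
\Big|R_n-\frac{\alpha^2}2a_2(X_n)\Big|\le\frac{K|\alpha|^3}{\sqrt n}.
\]
The function $a_2$ is continuous on $[0,1]$, and \eqref{eq:theta} gives
$a_2(\theta)=\theta/(1-\theta)=:s^2$. Thus $|R_n|$ is bounded by a constant
independent of $n$, and $R_n\to\alpha^2s^2/2$ in probability by \eqref{eq:lln}.
Since $|e^{\ii\alpha\sqrt n\,a_1(X_n)}|=1$, bounded convergence yields
\[
\Big|(1+z)^{-m_n}-e^{\alpha^2s^2/2}\,
\E\big[e^{\ii\alpha\sqrt n\,a_1(X_n)}\big]\Big|
\stackrel{\eqref{eq:exp}}{\le}
\E\big|e^{R_n}-e^{\alpha^2s^2/2}\big|\longrightarrow0.
\]
Also $(1+z)^{-m_n}\to1$, because $m_n|z|\to0$. Hence the characteristic function
of $\sqrt n\,a_1(X_n)$ tends to $e^{-\alpha^2s^2/2}$, and L\'evy's theorem gives
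$\sqrt n\,a_1(X_n)\Longrightarrow\mathcal N(0,s^2)$.

Finally, $a_1(\theta)=0$ and $a_1'(\theta)=-\varphi'(\theta)\ne0$. By
\eqref{eq:lln} we may therefore write $a_1(X_n)=(X_n-\theta)D_n$, where
$D_n\to-\varphi'(\theta)$ in probability. By Slutsky's lemma,
$\sqrt n(X_n-\theta)$ converges to a centred normal law with variance
$s^2/\varphi'(\theta)^2=\sigma^2$. \qed

\subsection{Proof of Lemma \ref{lem:close}}

If $L_2>m_n$, then either some component has size in $(m_n,2\theta n/3]$, or two
components together contain more than $4\theta n/3$ vertices. Take a union bound
over vertices and over pairs of vertices. By symmetry and
Lemma~\ref{lem:tails} with $\eta=\theta/3$,
\begin{align*}
\P[L_2>m_n]&\le n\,\P[\,m_n\le T_1\le2\theta n/3\,]
 +n^2\,\P[\,T_2\ge4\theta n/3\,]\\
&\le ne^{-cm_n}+4n^2e^{-c\theta n}\longrightarrow0.
\end{align*}
Together with \eqref{eq:lln}, this shows that $L_2\le m_n$ and $T_{m_n}>m_n^2$
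with probability tending to one. On this event, $\cC_{m_n}$ is a union of at
most $m_n$ components, and they cannot all have size at most $m_n$. So one of
them is the largest component, and each of the others has size at most $m_n$.
Hence $L_1\le T_{m_n}\le L_1+m_n^2$. \qed

\end{document}
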